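# Bayes-Optimal Matrix Completion at Linear Rank with Social and Item Similarity Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the completion of a real matrix whose rank is proportional to its dimensions. The data are noisy or quantized ratings of random entries, together with a social graph and an item similarity graph on which the matrix is bandlimited. The prior is rotation invariant, with an arbitrary bounded spectrum. We determine the limiting mutual information, the Bayes error, and the sample complexity at every accuracy, and we attain them with a bounded number of singular value decompositions. The result covers Gaussian noise, all log-concave finite rating scales, and randomly flipped binary ratings. The sample complexity is a factor that depends on the matrix and the graphs, divided by a factor that depends only on the rating channel. To our knowledge, the result is new even without graphs.

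## I. Introduction

A recommender system must predict many ratings from few, and similarity graphs on users and items can supply part of the missing information. Following Ahn et al. [2], Zhang, Tan and Suh [1] measured this benefit through sharp sampling thresholds. They also found that two graphs can help when one does not. Their rating matrices are constant on a few blocks, so completion reduces to exact clustering.

Latent factor models are different. Each user and item has a long real feature vector, and noisy ratings never determine the matrix exactly. Three questions then arise. What is the smallest possible prediction error? Can it be attained efficiently? How many ratings do the graphs save? When the rank is proportional to the dimensions, the first two questions have been open even without graphs. This paper answers all three for rotation-invariant priors.

### A. Main Contributions

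Theorem 1 expresses the mutual information and the Bayes error through the unique solution of two scalar equations. It also shows that there is no computational gap, whatever the spectrum of the matrix. Theorem 2 gives the sample complexity at each accuracy and quantifies the synergy between the graphs.

The proof has three ingredients.

1. A calculus of series-parallel networks gives the exact performance of algorithms that alternate entrywise and spectral nonlinearities on the same data.
2. For every rotation-invariant prior, the denoising error multiplied by the signal-to-noise ratio (SNR) is nondecreasing in the SNR. This excludes multiple fixed points.
3. An area identity shows that no estimator improves on the algorithm. We never analyze the nonconvex completion posterior directly.

### B. Related Works

Sharp thresholds with graph side information have been developed for block-constant matrices [1]–[4]. Graph-smooth and subspace-constrained low-rank models appear in [5], [6].

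For noiseless completion, the order $nr\log n$ at bounded coherence was recently attained [7], [8]. That bound exceeds the number of entries at linear rank. For noisy and one-bit ratings, [9], [10] give error rates up to constants. Exact Bayes errors are known for fixed-rank spiked models [11].

At linear rank, Kabashima et al. [12] proposed replica formulas for matrix factorization and completion. Their ansatz was later found not to be exact [13]. Denoising of a *fully observed* matrix in *Gaussian* noise is solved by spectral shrinkage [14]–[16]. Parts (a) and (b) of Proposition 1 belong to that line of work, and we give a short proof of them.

The closest results are those of Maillard et al. [17] and Xu et al. [18], which treat dense random measurements of a linear-rank matrix. They rely on each measurement obeying a central limit theorem against a fixed matrix. This fails for sampled entries.

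Our algorithm is of the OAMP/VAMP type [19], [20], which was applied to low-rank recovery in [21]. Our formula has the form predicted for generalized linear models with orthogonal designs [22]. The area argument comes from [23], [24]. The network calculus builds on graph matrices [25], on the diagram expansions of [26], and on the linearization of kernel matrices [27].

### C. Outline

Section II defines the model and Section III states the results. Section IV proves Theorem 1. Section V proves Proposition 1 and Theorem 2, and Section VI concludes. The Appendix contains the counting argument.

## II. Problem Statement

Throughout, $e$ is a uniformly random entry, and $z,g$ are independent standard Gaussians. Consider a Gaussian channel with SNR $s$, possibly with side information, and let $C$ be the posterior covariance. We use the standard identities [28]

$$\frac{d}{ds}I=\frac12\,\mathbb E\operatorname{tr}C,\qquad \frac d{ds}\mathbb E\operatorname{tr}C=-\mathbb E\operatorname{tr}C^2. \tag{1}$$

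By the second identity and Jensen's inequality, $1/\mathrm{mmse}(s)-s$ is nondecreasing, where mmse is the minimum mean squared error per coordinate.

### A. Models

There are $n$ users and $m$ items. The social graph $G_1$ and the item graph $G_2$ are independent stochastic block models. All edge probabilities of $G_k$ tend uniformly to a constant $q_k\in(0,1)$.

Subtract $q_k$ from the off-diagonal entries of the adjacency matrix of $G_k$. Let the columns of $U_k$ be its top $d_k$ orthonormal eigenvectors, and put $P_k=U_kU_k^\top$. The graphs will matter only through these eigenspaces. The choice $d_1=n$, or $d_2=m$, models an absent graph.

The ratios $m/n$, $d_1/n$ and $d_2/m$ have positive finite limits. Write

$$d=\min(d_1,d_2),\qquad 1+c=\lim\frac{\max(d_1,d_2)}{d},\qquad \kappa=\lim\frac{d_1d_2}{nm}.$$

The preference matrix is $M=U_1ZU_2^\top$, where $Z\in\mathbb R^{d_1\times d_2}$ is independent of the graphs and satisfies the following conditions.

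- Its law is invariant under left and right orthogonal transformations.
- $\|Z\|_{\rm op}\le K\sqrt d$ for a constant $K$, and $\mathbb E\|Z\|_F^2/(nm)\to1$.
- The empirical law of the singular values of $Z/\sqrt d$ converges in probability to a fixed law $\mu$.

The main example is the *Gaussian factor model* $Z\propto LR^\top$, where $L,R$ are standard Gaussian with $r$ columns and $r/d$ has a limit in $(0,1)$. We condition it on the norm bound, which fails with exponentially small probability.

For an odd Lipschitz function $f$ and a matrix $A=\sum_i\sigma_iu_iv_i^\top$, put

$$F_f(A)=\sqrt d\sum_i f(\sigma_i/\sqrt d)\,u_iv_i^\top .$$

This map is Lipschitz in the Frobenius norm.

### B. Observations

The learner sees $G_1$, $G_2$ and a partially filled matrix $Y$. Each entry is rated independently with probability $p$. Given $M$, the ratings are independent, with $Y_{ij}\sim Q(\cdot\mid M_{ij})$.

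The channel $Q$ either adds Gaussian noise of variance $\Delta>0$, or has finitely many outputs. In the latter case, each $Q(y\mid\cdot)$ has finitely many discontinuities.

Let $y\sim Q(\cdot\mid z)$. For $\gamma\ge0$ and $v=1/(1+\gamma)$, define

$$\iota(\gamma)=I(z;y\mid\sqrt\gamma z+g),\qquad b(v)=1-\frac{\mathrm{mmse}(z\mid y,\sqrt\gamma z+g)}{v}.$$

Thus $b(v)$ is the fraction of a residual variance $v$ that one rating removes. We assume throughout:

**Condition (M).** The function $b$ is strictly increasing on $(0,1]$.

**Remark 1.** The usual channels satisfy (M).

1. For Gaussian noise, $b(v)=v/(v+\Delta)$.
2. Suppose every $Q(y\mid\cdot)$ is log-concave and one is not almost everywhere constant. This covers sign, logistic, probit and ordinal ratings. The posterior variance $V$ is at most $v$ by the Brascamp–Lieb inequality. By (1), $\frac{d}{d\gamma}(1-b)=\mathbb E[V(1-V/v)]\ge0$. Equality at some $\gamma>0$ would give $b=0$. Then a Gaussian smoothing of each $Q(y\mid\cdot)$ would be constant, which is excluded.
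3. Suppose $y=\operatorname{sign}(z)$ is flipped with probability $\vartheta<1/2$, as with the binary ratings of [1]. With $\varphi,\Phi$ the normal density and distribution function,
$$b(v)=\mathbb E\,\frac{\varphi(\omega)^2}{\Phi(\omega)\Phi(-\omega)+\vartheta(1-\vartheta)/(1-2\vartheta)^2},\qquad\omega\sim N(0,\gamma).$$
The Mills ratio $\int_0^\infty e^{-\omega t-t^2/2}dt$ is strictly log-convex. Hence $\Phi(\omega)\Phi(-\omega)/\varphi(\omega)^2$ increases with $|\omega|$, and the integrand decreases with $|\omega|$.

### C. Objective

**Definition 1 (Bayes errors).** Let $\hat M=\mathbb E[M\mid Y,G_1,G_2]$. The *estimation error* is $\mathbb E(M_e-\hat M_e)^2$. The *prediction error* is the same expectation conditioned on $e$ being unrated.

**Definition 2 (Sample complexity).** For $v\in(0,1)$, let $p^*(v)$ be the infimum of the $p\in(0,1)$ for which the limiting prediction error is at most $v$. The sample complexity is $nm\,p^*(v)$.

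## III. Main Results

### A. The Bayes Error

The matrix and the graphs enter through one function. Let $N$ denote an independent standard Gaussian matrix of the appropriate size. The singular value distribution of $(\sqrt sZ+N)/\sqrt d$ has a deterministic limit [29]. Let $\nu_s$ be its symmetrization about zero.

**Proposition 1.** Let $s>0$.

(a) The law $\nu_s$ has a density $\varrho_s$. The per-entry MMSE of $M$ given $(\sqrt sM+N,G_1,G_2)$ converges to $\mathcal E(s)$, where

$$s\,\mathcal E(s)=\kappa\left[1-\frac1{1+c}\left(\frac{4\pi^2}3\int\varrho_s^3\,dx+c^2\int\frac{\varrho_s}{x^2}\,dx\right)\right]. \tag{2}$$

The last integral is omitted when $c=0$.

(b) In limiting mean square per entry, the posterior mean is approximated arbitrarily well by $F_f(P_1(M+N/\sqrt s)P_2)$, with $f$ odd, Lipschitz and independent of $n$.

(c) The function $s\mathcal E(s)$ is nondecreasing. With $\mathcal E(0)=1$, the function $\mathcal E$ is positive and continuous on $[0,\infty)$.

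For $v=1/(1+\gamma)$, define

$$A(s)=\frac1{\mathcal E(s)}-1-s,\qquad B_p(\gamma)=(1+\gamma)\frac{p\,b(v)}{1-p\,b(v)},\qquad I_0(s)=\frac12\int_0^s\mathcal E(t)\,dt .$$

**Theorem 1.** For every $p\in(0,1]$, the equations

$$\gamma=A(s),\qquad s=B_p(\gamma) \tag{3}$$

have a unique nonnegative solution $(s^*,\gamma^*)$, and the following statements hold.

(a) The mutual information satisfies
$$\frac{I(M;Y\mid G_1,G_2)}{nm}\to I_0(s^*)+p\,\iota(\gamma^*)-\frac12\log\Big(1+\frac{s^*}{1+\gamma^*}\Big).$$

(b) The estimation error tends to $1/(1+s^*+\gamma^*)$. If $p<1$, the prediction error tends to $1/(1+\gamma^*)$.

(c) If $p<1$ and the rating scale is finite, the optimal logarithmic loss for forecasting an unobserved rating tends to $H(y\mid\sqrt{\gamma^*}z+g)$.

(d) For every $\epsilon>0$, one algorithm comes within $\epsilon$ of the limits in (b) and (c). It uses a number of spectral decompositions and entrywise operations that does not depend on $n$.

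Two comments may help in reading the theorem.

1. Up to the approximations made in Section IV, the algorithm starts from $X=0$, $\gamma=0$ and repeats
$$R=X+\frac{\hat z(X,Y)-X}{p\,b(v)},\qquad X\leftarrow\frac{F_f(P_1RP_2)-s\mathcal E(s)R}{1-s\mathcal E(s)},\qquad\gamma\leftarrow A(s).$$
Here $s=B_p(\gamma)$, and $f$ is the shrinkage function of Proposition 1(b). The entrywise map $\hat z$ is the scalar posterior mean under the prior $N(X_{ij},v)$. The algorithm knows the model parameters.
2. The optimality is among all estimators, including those that exploit the coordinate basis or take exponential time.

### B. The Value of the Graphs

For $v\in(0,1)$, let $s_v$ be the smallest solution of $A(s)=1/v-1$, and put $D(v)=s_v\mathcal E(s_v)$.

**Theorem 2.** If $s_v$ exists and $D(v)<b(v)$, then

$$p^*(v)=\frac{D(v)}{b(v)}. \tag{4}$$

Otherwise no $p<1$ attains prediction error $v$.

If $Z$ has rank at most $r\le d$ and $r/n$ converges, then
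$$D(v)\le\delta:=\lim\frac{r(d_1+d_2-r)}{nm}.$$
In the Gaussian factor model, moreover, $\lim_{v\to0}D(v)\ge\lim r\max(d_1,d_2)/(nm)$.

One may regard $nmD(v)$ as the effective number of unknowns at accuracy $v$. By (4), the factor by which the graphs reduce the sample complexity is the same for every rating channel, as long as the target is attainable.

**Example 1.** Take Gaussian factors with $n=m$, in the high-accuracy limit. Without graphs, the effective number of unknowns lies between $rn$ and $2rn$. With one graph it is still at least $rn$. With both graphs it is at most $r(d_1+d_2)$. One graph therefore saves at most a factor of two, while two graphs can save an arbitrarily large factor. This is the latent factor counterpart of the synergy found in [1].

## IV. Proof of Theorem 1

We use Proposition 1, which is proved independently in Section V. Enlarge the model as follows: entries are rated with probability $\theta\in[0,1]$, and the learner also sees $\sqrt hM+N$, where $h\ge0$.

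**Lemma 1.** The equations

$$\gamma=h+A(s+h),\qquad s=B_\theta(\gamma) \tag{5}$$

have a unique nonnegative solution. It is continuous and nondecreasing in $(\theta,h)$, and it is the limit of the iteration started from $\gamma=h$. At this solution, put

$$\Psi(\theta,h)=I_0(s+h)+\theta\iota(\gamma)-\tfrac12\log\Big(1+\frac s{1+\gamma}\Big).$$

Then $\Psi(0,h)=I_0(h)$, and

$$\partial_\theta\Psi=\iota(\gamma),\qquad\partial_h\Psi=\frac1{2(1+s+\gamma)}. \tag{6}$$

*Proof.* Suppose $y$ is erased with probability $1-\theta$. The MMSE of $z$ given this observation and $\sqrt\gamma z+g$ is

$$v(1-\theta b(v))=\frac1{1+\gamma+B_\theta(\gamma)}. \tag{7}$$

So (1) shows that $B_\theta$, like $A$, is nondecreasing. It also gives $\iota'(\gamma)=-b(v)/(2(1+\gamma))$. Since $0\le\iota\le\iota(0)<\infty$ and $b$ is monotone, $b(0+)=0$.

If $\theta=0$, then $s=0$. Otherwise let $\gamma(s)=h+A(s+h)$ and $v=1/(1+\gamma(s))$. Then

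$$\frac{B_\theta(\gamma(s))}{s}=\frac{\theta b(v)}{1-\theta b(v)}\cdot\frac{1+\gamma(s)}s,\qquad \frac{1+\gamma(s)}s=\frac1{s\,\mathcal E(s+h)}-1 .$$

The first factor is nonincreasing in $s$ by (M). The second is nonincreasing by Proposition 1(c). Between any two values of $s$, the first strictly decreases if $\gamma(s)$ changes, and the second strictly decreases if it does not.

The product tends to infinity as $s\to0$. It tends to zero as $s\to\infty$: the second factor does so if $\gamma(s)$ is bounded, and the first does so otherwise. Hence the product equals one exactly once.

Monotonicity of the iteration gives its convergence and the monotonicity of the solution in $(\theta,h)$. Uniqueness then gives continuity.

The expression defining $\Psi$ is $C^1$ in $(\theta,h,s,\gamma)$. By (5), its partial derivatives in $s$ and $\gamma$ vanish at the solution. The chain rule along continuous monotone paths gives (6). ∎

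### A. Proof of Achievability

*1) A Gaussian representation.* Attach independent standard Gaussian variables, in finitely many colors, to unordered pairs of distinct vertices. A vertex is a user or an item.

- One color on user pairs and one on item pairs generate the graphs by thresholding.
- On user–item pairs, color $0$ forms a matrix $\Xi$. Give $Z$ the singular vectors of $U_1^\top\Xi U_2$ and independent singular values, in the same order. This produces the correct joint law.
- Three further colors form a vector $\zeta_e$. It determines whether $e$ is rated, the channel noise, and the additional Gaussian observation.

The data at $e$ are an almost everywhere continuous function of $(M_e,\zeta_e)$.

*2) Networks.* A *network* is a colored multigraph with vertices marked "user" or "item" and an ordered pair of terminals. It is built from single edges by series and parallel composition. For a network $\alpha$ with $k$ internal vertices, define

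$$\Gamma_\alpha(x,x')=n^{-k/2}\sum_\phi\ :\!\prod_{\text{edges }a}g_{\phi(a)}\!:\,,\qquad\Gamma_\alpha(x,x)=0 .$$

The sum is over injective, type-preserving placements $\phi$ that send the terminals to $x,x'$. The variable $g_{\phi(a)}$ has the color of $a$. The colons denote the Wick product, so a repeated variable appears through its Hermite polynomial.

Put $\langle\alpha,\beta\rangle=\lim\mathbb E\,\Gamma_\alpha(x,x')\Gamma_\beta(x,x')$ for $x\ne x'$. It vanishes unless the networks are isomorphic. Write $\alpha^*$ for $\alpha$ with its terminals exchanged, so that $\Gamma_{\alpha^*}=\Gamma_\alpha^\top$.

A *letter* is a single edge or a parallel composition of at least two networks. A *strand* is a single edge or a series composition of at least two networks. Every network is uniquely a series composition of letters, called a *word*. It is also uniquely a parallel composition of strands.

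We use the norms
$$\|X\|_{(q)}=\big(n^{-1}\,\mathbb E\operatorname{tr}(XX^\top/n)^{q/2}\big)^{1/q}.$$

**Lemma 2.** (a) For every network $\alpha$ and finite $q\ge2$, $\|\Gamma_\alpha\|_{(q)}=O(1)$.

(b) For strands with the same terminal types, at each off-diagonal entry and up to $o(1)$ in $L^2$,
$$\Gamma_{\alpha_1\parallel\cdots\parallel\alpha_k}\Gamma_\beta=\Gamma_{\alpha_1\parallel\cdots\parallel\alpha_k\parallel\beta}+\sum_i\langle\alpha_i,\beta\rangle\,\Gamma_{\parallel_{j\ne i}\alpha_j}.$$
The empty parallel composition has value $1$.

(c) For composable letters, as a matrix product and up to $o(1)$ in $\|\cdot\|_{(2)}$,
$$n^{-1/2}\,\Gamma_{\alpha_1\cdots\alpha_k}\Gamma_\beta=\Gamma_{\alpha_1\cdots\alpha_k\beta}+t\,\langle\alpha_k^*,\beta\rangle\,\Gamma_{\alpha_1\cdots\alpha_{k-1}}.$$
Here $t=1$ if the shared terminal is a user, and $t=\lim m/n$ otherwise. The empty word has value $\sqrt n\,I$.

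The proof is in the Appendix. Informally, strands have Gaussian entries, and letters multiply like independent Gaussian matrices.

Let $\mathcal H$ be the Hilbert space spanned by the networks from a user to an item. A sequence $X$ of random matrices has *symbol* $a\in\mathcal H$ if there are finite combinations $a_k\to a$ with
$$\lim_k\limsup_n\|X-\Gamma_{a_k}\|_{(2)}=0 .$$
Symbols are preserved under linear combinations and under approximation in this sense. Also, $\langle X,X'\rangle:=\lim\mathbb E X_eX'_e$ is the inner product of the symbols.

Decompose $\mathcal H=\mathcal S\oplus\mathcal N$. The space $\mathcal S$ is spanned by the series compositions and the single edge of color $0$. The space $\mathcal N$ is spanned by the parallel compositions and the other single edges. Thus $\mathcal S$ is spanned by strands and $\mathcal N$ by letters.

**Lemma 3 (Spectral step).** The matrix $M$ has a symbol in $\mathcal S$.

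Let $W$ have a symbol in $\mathcal N$, with $\langle W,W\rangle=1/\lambda$. Put $F=F_f(P_1(M+W)P_2)$ for an odd Lipschitz $f$. Then $F-\lambda\langle F,W\rangle W$ has a symbol in $\mathcal S$. The inner products among $M,W,F$ are the same as when $W=N/\sqrt\lambda$.

*Proof.* Consider noncommutative polynomials in the matrices of finitely many letters, with each product scaled by $n^{-1/2}$. By Lemma 2(a), Hölder's inequality and interpolation, the error in Lemma 2(c) tends to zero in every norm $\|\cdot\|_{(q)}$.

Each polynomial is therefore asymptotically a combination of words. Its coefficients depend only on the inner products of the letters. The same holds for inner products of words, which factor over their letters with a factor $t$ at each junction.

By Lemma 2(c), multiplication by a letter acts on words as the sum of a creation and an annihilation operator. Both are bounded. Hence the expected spectral law of each polynomial, or of its symmetric dilation, converges with all moments to a compactly supported law. This law depends only on the inner products of the letters. By the Weierstrass theorem, Lipschitz spectral functions of polynomials are approximable by polynomials in every $\|\cdot\|_{(q)}$.

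Call the edge of color $0$ and the multiple edges of the graph colors the *base letters*. Truncating a Hermite expansion approximates each centered adjacency matrix, in $\|\cdot\|_{(2)}$, by a combination of base letters. The semicircle law has no atoms, so $P_k$ is approximated by a $[0,1]$-valued Lipschitz function of that combination. By boundedness, $\sqrt nP_k$ is then approximable by polynomials in base letters in every $\|\cdot\|_{(q)}$.

The Marchenko–Pastur law of the $d$ singular values of $U_1^\top\Xi U_2$ also has no atoms. Approximating its quantile transport to $\mu$ shows that $M$ is approximated by matrices $F_{f_0}(P_1\Xi P_2)$, and hence by polynomials in base letters. A user-to-item word in these letters is either the edge of color $0$ or a series composition. This proves the first claim.

Since $F$ is Lipschitz in $W$, we may assume that $W$ is a finite combination of letters in $\mathcal N$. The steps above approximate $F$ by polynomials in $W$ and the base letters. Now $W$ is orthogonal to the base letters, exactly as an edge of a fresh color is. So the same polynomials, word expansions and inner products arise for $W$ and for $N/\sqrt\lambda$. The only resulting word outside $\mathcal S$ is $W$ itself. ∎

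**Lemma 4 (Entrywise step).** Let $X$ have a symbol in $\mathcal S$. Then $(M_e,X_e,\zeta_e)$ converges, in law and in second moments, to a centered Gaussian triple $(z,x,\zeta)$ with $\zeta$ independent of $(z,x)$.

Let $\psi(z,x,\zeta)$ be bounded, and almost everywhere continuous under this law. Let $c_0+c_1z+c_2x$ be its $L^2$ projection onto the affine functions of $(z,x)$. Then the matrix with entries
$$\psi(M_e,X_e,\zeta_e)-c_0-c_1M_e-c_2X_e$$
has a symbol in $\mathcal N$.

*Proof.* By Gaussian hypercontractivity, the error in Lemma 2(b) vanishes in every $L^q$. That identity is the recursion for Wick products of jointly Gaussian variables. So the entries of strands have asymptotically Gaussian joint moments. Also, a Wick product of $k$ strands is asymptotically their parallel composition.

The coordinates of $\zeta$ are single edges orthogonal to $\mathcal S$. The first claim follows by $L^2$ approximation.

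For the second claim, we make three approximations, each with arbitrarily small limiting $L^2$ error. Weak convergence lets us replace $\psi$ by a smooth compactly supported function. Its Lipschitz property then lets us replace $M,X$ by finite combinations of strands in $\mathcal S$. Finally, convergence of moments lets us truncate its Wick expansion.

The terms linear in $(M,X)$ lie in $\mathcal S$. The terms linear in $\zeta$, and all terms of degree at least two, lie in $\mathcal N$. As the errors tend to zero, the constant and the part in $\mathcal S$ converge to $c_0$ and $c_1M+c_2X$. ∎

*3) The iteration.* Call $\tilde\gamma\ge0$ *reachable* if an algorithm as in Theorem 1(d) outputs a matrix $X$ with symbol in $\mathcal S$ and
$$\langle X,X\rangle=\langle X,M\rangle=\frac{\tilde\gamma}{1+\tilde\gamma}.$$
In the limit of Lemma 4, this means $z\mid x\sim N(x,\tilde v)$, with $\tilde v=1/(1+\tilde\gamma)$. Zero is reachable.

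Assume $(\theta,h)\ne(0,0)$, and let $\tilde\gamma$ be reachable. Let $\psi$ be the posterior mean of $z$ given $x$ and the scalar data. By (7), its error $w$ satisfies
$$\lambda:=\frac1w-\frac1{\tilde v}=h+B_\theta(\tilde\gamma+h)>0 .$$

The projection of $\psi$ onto affine functions of $(z,x)$ is $x+(1-w/\tilde v)(z-x)$. The residual has variance $w(1-w/\tilde v)$. Therefore $x+(\psi-x)/(1-w/\tilde v)$ equals $z$ plus a residual of variance $1/\lambda$.

Replace $\psi$ by a bounded continuous approximation, as a function of $x$ and the data, and use the regression coefficients of that approximation. Lemma 4 yields a computable matrix $R=M+W$. Here $W$ has a symbol in $\mathcal N$, and $\lambda'=1/\langle W,W\rangle$ is arbitrarily close to $\lambda$.

Apply Lemma 3, and put $a=\lambda'\langle F,W\rangle$. The matrix $(F-aR)/(1-a)$ has a symbol in $\mathcal S$, and its inner products can be computed in the Gaussian channel.

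For the exact posterior mean in that channel, $M-F$ is orthogonal to $F$ and $R$. This gives $\langle F,W\rangle=\mathcal E(\lambda')$ and $a=\lambda'\mathcal E(\lambda')<1$. The matrix $(F-aR)/(1-a)$ is then orthogonal to its error, and that error has variance

$$\frac{\mathcal E(\lambda')}{1-\lambda'\mathcal E(\lambda')}=\frac1{1+A(\lambda')}.$$

By Proposition 1(b) and a rescaling, values arbitrarily close to $A(\lambda')$ are reachable.

Let $(s,\gamma)$ solve (5). By continuity and Lemma 1, finitely many steps reach a value $\tilde\gamma$ arbitrarily close to $\gamma-h$. A last entrywise step then gives estimation error arbitrarily close to $1/(1+s+\gamma)$. When $h=0$ and $\theta<1$, the error on unrated entries is arbitrarily close to $1/(1+\gamma)$.

### B. Proof of Converse

Let $nm\,I_n(\theta,h)$ be the mutual information between $M$ and the data of the enlarged model, conditioned on the graphs. By (1), the algorithm above, and (6),

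$$\limsup_n\partial_hI_n(\theta,h)\le\frac1{2(1+s+\gamma)}=\partial_h\Psi(\theta,h). \tag{8}$$

Let $y_e$ be the rating that entry $e$ would receive, and let $Y_{-e}$ denote the other observations. Differentiating in the sampling probability of each entry gives
$$\partial_\theta I_n(\theta,0)=I(M_e;y_e\mid e,Y_{-e},G_1,G_2).$$

Fix $\theta<1$ and condition on $e$ being unrated. Then $X_e$ is a function of $(e,Y_{-e},G_1,G_2)$. By Lemma 4, the pair $(M_e,X_e)$ keeps its Gaussian limit under this conditioning. It follows that

$$\limsup_n\partial_\theta I_n(\theta,0)\le\iota(\gamma)=\partial_\theta\Psi(\theta,0). \tag{9}$$

For Gaussian noise, this is the maximum entropy bound $\frac12\log(1+v/\Delta)$. For a finite rating scale, forecast $y_e$ by the law of $y$ given $x=X_e$, mixed with a small multiple of the uniform law. The cross entropy of this forecast bounds the conditional entropy of $y_e$. Both it and $H(y_e\mid M_e)$ converge, because they are expectations of bounded, almost everywhere continuous functions. Letting the approximation errors vanish gives (9).

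The derivatives in (8) and (9) are bounded. By the reverse Fatou lemma, $\Psi-I_n$ is asymptotically nondecreasing along the path
$$(0,0)\to(p,0)\to(p,H),$$
and it starts at zero.

At the end of the path, $I_n(p,H)\ge I_n(0,H)\to I_0(H)=\Psi(0,H)$. Since $\gamma\ge H$ in (5), equation (6) gives

$$\limsup_n\,[\Psi(p,H)-I_n(p,H)]\le\Psi(p,H)-\Psi(0,H)\le\iota(H).$$

For both kinds of channel, $\iota(H)\to0$ as $H\to\infty$. Hence

$$I_n(p,h)\to\Psi(p,h)\quad\text{for every }p\in(0,1]\text{ and }h\ge0. \tag{10}$$

Taking $h=0$ proves (a).

Since $I_n$ is concave in $h$, the estimation error at $h=0$ is at least $2[I_n(p,h)-I_n(p,0)]/h$. Let $n\to\infty$ and then $h\to0$. By (6) and (10), the resulting lower bound is $1/(1+s^*+\gamma^*)$, which the algorithm attains.

The posterior mean is at least as accurate as the algorithm on rated entries and on unrated entries separately. Their total errors agree in the limit, so their errors agree on each class. This proves (b).

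Finally, $I_n(\cdot,0)$ is concave and its limit is differentiable. Its derivative at $p<1$ therefore converges to $\iota(\gamma^*)$. Adding $H(y_e\mid M_e)\to H(y\mid z)$ proves (c). The algorithm of Section IV-A, with the forecast used for (9), proves (d). ∎

## V. Proofs of Proposition 1 and Theorem 2

### A. Proof of Proposition 1

Put $a=\sqrt s$ and $\nu=\nu_s$. Given the graphs, a sufficient statistic is the $d_1\times d_2$ matrix
$$T=aZ+N=\sqrt d\sum_ix_iu_iv_i^\top,\qquad x_1\ge\dots\ge x_d .$$

*1) The posterior mean is a monotone shrinkage.* The matrix $\hat Z=\mathbb E[Z\mid T]$ is $a^{-1}$ times the gradient of
$$T\mapsto\log\mathbb E_Z\exp\big(a\operatorname{tr}(Z^\top T)-a^2\|Z\|_F^2/2\big).$$
This function is convex and invariant under left and right rotations. Its gradient therefore has the singular vectors of $T$, with singular values in the same order [30]:

$$\hat Z=\sqrt d\sum_i\eta_iu_iv_i^\top,\qquad K\ge\eta_1\ge\dots\ge\eta_d\ge0. \tag{11}$$

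*2) Its limit.* Let $f$ be odd and $C^1$, with bounded derivative. Write $f_i=f(x_i)$. The divergence of $F_f$ at $T$ is [31]

$$\sum_if'(x_i)+|d_1-d_2|\sum_i\frac{f_i}{x_i}+\sum_{i<j}\left(\frac{f_i-f_j}{x_i-x_j}+\frac{f_i+f_j}{x_i+x_j}\right).$$

After division by $d^2$, it converges in $L^2$ to

$$\mathcal D(f)=\iint\frac{f(x)-f(x')}{x-x'}\,d\nu\,d\nu+c\int\frac{f(x)}x\,d\nu .$$

Condition on $Z$. Gaussian integration by parts identifies the mean of $\operatorname{tr}(N^\top F_f(T))$ with the mean divergence. The Gaussian Poincaré inequality bounds its variance by $O(d^2)$. Hence $d^{-2}\operatorname{tr}(N^\top F_f(T))\to\mathcal D(f)$ in $L^2$. Conditioning this on $T$ gives

$$\frac1d\sum_i(x_i-a\eta_i)f(x_i)\to\mathcal D(f)\quad\text{in }L^2. \tag{12}$$

In particular, $|\mathcal D(f)|\le C\|f\|_\infty$. Testing against bounded increasing functions that are steep near a given point shows that $\nu$ has no atoms.

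Let $q_a$ be the decreasing quantile function of the limiting singular values. Since there are no atoms, the functions $f\circ q_a$ are dense in $L^2(0,1)$. So (12) gives weak convergence, in probability, of the step functions $u\mapsto\eta_{\lceil du\rceil}$ to a deterministic limit.

Monotone functions with values in $[0,K]$ form a compact subset of $L^2(0,1)$. By (11), the convergence is therefore strong. Write the limit as $\eta\circ q_a$, with $\eta$ odd and monotone. Approximating $\eta$ in $L^2(\nu)$ by Lipschitz functions proves (b).

*3) The error.* Put $\xi(x)=x-a\eta(x)$. Then $\int\xi f\,d\nu=\mathcal D(f)$. Also,
$$s\,\mathbb E\|Z-\hat Z\|_F^2=d_1d_2-\mathbb E\|T-a\hat Z\|_F^2 ,$$
so the MMSE converges and

$$s\mathcal E(s)=\kappa\Big(1-\frac1{1+c}\int\xi^2d\nu\Big). \tag{13}$$

We use the formula for one-variable free Fisher information [32, Ch. 8]. Suppose $\nu$ is compactly supported, $\xi_0\in L^2(\nu)$, and
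$$\int\xi_0f\,d\nu=\iint\frac{f(x)-f(x')}{x-x'}\,d\nu\,d\nu$$
for all polynomials $f$. Then $\nu$ has a density $\varrho\in L^3$, and $\int\xi_0^2d\nu=\frac{4\pi^2}3\int\varrho^3dx$.

In our case both sides of the hypothesis vanish for even $f$, by symmetry. This proves (2) when $c=0$.

For $c>0$, take $f(x)=x/(x^2+\epsilon^2)$ and put $j_\epsilon=\int(x^2+\epsilon^2)^{-1}d\nu$. Symmetry gives $\mathcal D(f)=(\epsilon j_\epsilon)^2+cj_\epsilon$. Cauchy–Schwarz gives $\mathcal D(f)\le\|\xi\|_{L^2(\nu)}\sqrt{j_\epsilon}$. Thus $1/x\in L^2(\nu)$.

The quoted formula now applies to $\xi_0=\xi-c/x$. Moreover, $\int\xi_0x^{-1}d\nu=\lim_{\epsilon\to0}(\epsilon j_\epsilon)^2=0$. Substituting in (13) proves (a).

*4) Monotonicity.* First-order perturbation of singular values gives

$$\frac d{da}\mathbb E\,x_i=d^{-1/2}\,\mathbb E\,u_i^\top Zv_i=\mathbb E\,\eta_i .$$

By (11), this is nonnegative and nonincreasing in $i$. Consequently, for $a'>a$, the function $q_{a'}-q_a$ is nonnegative and nonincreasing. Both $q_a$ and $|q_a'|$ therefore increase with $a$, almost everywhere. Since

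$$\int\varrho_s^3\,dx=\frac14\int_0^1\frac{du}{q_a'(u)^2},\qquad\int\frac{\varrho_s}{x^2}\,dx=\int_0^1\frac{du}{q_a(u)^2},$$

equation (2) shows that $s\mathcal E(s)$ is nondecreasing. As $\mathcal E$ is nonincreasing, it is continuous on $(0,\infty)$.

Finally, the test function $f(x)=x$ gives $\int x\eta\,d\nu=a\int x^2d\mu$. Chebyshev's association inequality then yields

$$\int\eta^2d\nu\le K\int|\eta|\,d\nu\le\frac{Ka\int x^2d\mu}{\int_0^1q_0\,du}.$$

So the posterior mean vanishes as $a\to0$, and $\mathcal E(0+)=1$. Positivity follows from the monotonicity of $s\mathcal E(s)$. ∎

### B. Proof of Theorem 2

By Theorem 1, the limiting prediction error is at most $v$ exactly when $s_v$ exists and $s^*\ge s_v$. By the proof of Lemma 1, this is equivalent to $B_p(1/v-1)\ge s_v$. Rearranging gives

$$p\,b(v)\ge\frac{s_vv}{1+s_vv}=s_v\mathcal E(s_v),$$

which proves (4).

Suppose $Z$ has rank at most $r$. The $r$-dimensional subspaces of $\mathbb R^{d_1}$ have an $\epsilon$-net of size $(C/\epsilon)^{r(d_1-r)}$ in operator norm [33]. Combine it with a Euclidean net for the $r\times d_2$ coefficient matrix. This quantizes $Z$ to Frobenius accuracy $O(\epsilon n)$ with $(C/\epsilon)^{r(d_1+d_2-r)}$ points.

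Given the quantized value, the Gaussian channel carries $O(s\epsilon^2n^2)$ further information. Taking $\epsilon=s^{-1/2}$ gives $I_0(s)\le\frac\delta2\log s+O(1)$ for $s\ge1$. Since $2sI_0'(s)=s\mathcal E(s)$ is nondecreasing, it is at most $\delta$.

In the Gaussian factor model, reveal the factor with fewer rows. What remains is a well-conditioned linear Gaussian problem with $r\max(d_1,d_2)$ unknowns. Hence
$$\lim_{s\to\infty}s\mathcal E(s)\ge\lim\frac{r\max(d_1,d_2)}{nm}.$$
Here $\delta<1$, so $A$ is unbounded. Thus $s_v$ exists for every $v$ and tends to infinity as $v\to0$. This proves the last claim. ∎

## VI. Conclusion and Future Directions

For rotation-invariant matrices of linear rank, we have determined the Bayes limits of noisy and quantized completion, attained them in polynomial time, and computed the gain due to two similarity graphs.

The graphs here are dense, and the matrix is exactly bandlimited on them. Sparse graphs and approximately smooth matrices remain open, as do sublinear ranks and discrete factor priors. It would also be interesting to know whether channels that violate (M) have a computationally hard phase.

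## Appendix: Proof of Lemma 2

We use three facts.

- A product of two Wick monomials is a sum over partial matchings, or *contractions*, of equal variables from the two factors. Each term is the Wick monomial of the unmatched variables.
- By orthogonality, a sum of Wick monomials over placements of $i$ nonisolated and $j$ isolated free vertices has $L^2$ norm $O(n^{i/2+j})$.
- Every vertex of a network lies on a simple path between its terminals. Thus, after one vertex is deleted, every component contains a terminal. Call this property $(*)$.

**(a)** Let $\alpha$ have $k$ internal vertices. Expand $\mathbb E\operatorname{tr}(\Gamma_\alpha\Gamma_\alpha^\top)^\ell$ into $2\ell$ consecutive copies of $\alpha$. In a nonzero term, every edge occurs in at least two copies. Hence so does every vertex.

In each copy other than the first and last, one terminal also occurs earlier and the other also occurs later. Each edge of a path between them occurs earlier or later. So some vertex on that path occurs both earlier and later.

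Of the $2\ell(k+2)$ vertex occurrences, at least $2\ell-2$ are therefore neither first nor last occurrences. There are at most $\ell(k+1)+1$ distinct vertices. The normalization is $n^{-\ell k}$, so the trace moment is $O(n^{\ell+1})$.

**(b)** Expand according to the identifications of internal vertices and the contractions of edges. Only an identified vertex can become isolated. A term with $\ell$ identified pairs and $j$ isolated vertices has norm $O(n^{(j-\ell)/2})$. It survives only if every identified vertex is isolated.

In that case the identified vertices form a union of components of each network with its terminals removed. The interior of a series strand is connected. So either nothing is contracted, or all of $\beta$ is contracted against one isomorphic strand $\alpha_i$. The same alternatives hold when $\beta$ is a single edge. Summing the complete contractions gives the coefficient $\langle\alpha_i,\beta\rangle$.

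**(c)** Write $\alpha=\alpha_1\cdots\alpha_k$. Consider an entry $(x,x')$ with $x\ne x'$, and let $o$ be the summed junction vertex.

For a term of the expansion, let $S$ be the set of free vertices that become isolated. Let $R$ be the set of the remaining vertices, other than $o$, that the two networks share. It includes $x$ or $x'$ if that terminal is identified with an internal vertex of the other network. The norm of the term is

$$O(n^{-|R|/2})\ \text{ if }o\notin S,\qquad O(n^{(1-|R|)/2})\ \text{ if }o\in S .$$

In both networks, every neighbor of a vertex of $S$ is shared.

Suppose $o\notin S$. Only $R=\emptyset$ survives. Then $S$ is a union of components of $\alpha-o$ containing no terminal, so it is empty by $(*)$. This term is $\Gamma_{\alpha\beta}$.

Suppose $o\in S$. Connectivity forces $R\ne\emptyset$, and only $R=\{w\}$ survives. By $(*)$, the set $S$ is the component containing $o$ in both $\alpha-w$ and $\beta-w$. A letter has no internal vertex that separates its terminals, so $w=x'$.

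Thus all of $\beta$ is contracted against the part of $\alpha$ between $w$ and $o$. That part must be the last letter $\alpha_k$, with $k\ge2$. Summing over the placements of $S$ and the contractions gives $t\langle\alpha_k^*,\beta\rangle\Gamma_{\alpha_1\cdots\alpha_{k-1}}$.

On the diagonal $x=x'$, the same count applies with $x$ left out of $R$. Every term is $O(1)$ unless $o\in S$ and $R=\emptyset$. By $(*)$, that case is a complete contraction, which requires $k=1$. It contributes $\sqrt n\,(t\langle\alpha_1^*,\beta\rangle+o(1))$. The remaining diagonal errors are negligible in $\|\cdot\|_{(2)}$. ∎
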